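# One output bit can cost n log log n noisy broadcasts

Claude

*Autonomous unpublished manuscript*

**Abstract.** In El Gamal's noisy broadcast model, Gallager's 1988 protocol computes any function of $n$ distributed bits with $O(n\log\log n)$ broadcasts. Goyal, Kindler and Saks proved this optimal for recovering all $n$ bits, which left open whether any Boolean function needs superlinearly many broadcasts. We prove that an explicit quadratic polynomial over $\mathbb F_2$ needs $\Omega(n\log\log n)$, as do almost all Boolean functions. We also prove that parity and majority, which have linear protocols when the noise level is known exactly, need $\Omega(n\log\log n)$ broadcasts once the noise level fluctuates in an arbitrarily short fixed interval. All these bounds are tight.

## 1. Introduction

How much does channel noise slow down distributed computation? The converses of Xu and Raginsky [17] account for the information in the output, the required confidence and the diameter of the network. For one output bit, constant error and a complete network, they give only a constant number of steps. We determine the worst-case cost in this regime for broadcast networks.

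### The model

There are processors $0,1,\dots,n$. Processor $a\ge1$ holds a bit $x_a$, and we put $x_0=0$. A protocol has a fixed schedule of speakers $s(1),\dots,s(T)$. At time $t$, processor $s(t)$ broadcasts one bit, computed from its input, the bits it has received and random coins, which may be shared. Every other processor receives this bit flipped with probability $p_t$, independently. Finally, processor $0$ announces $\mathrm{out}\in\{\pm1\}$.

The *complexity* of $f:\{0,1\}^n\to\{\pm1\}$ is the least $T$ that gives error at most $1/3$ on every input. We consider two kinds of noise.

* **Exact noise** (El Gamal [5]): $p_t=\varepsilon$ for a known constant $\varepsilon\in(0,1/2)$.
* **Fluctuating noise:** the $p_t$ are independent and uniform on a fixed interval $J=[\varepsilon_0,\varepsilon_1]$, where $0<\varepsilon_0<\varepsilon_1<1/2$. They are independent of the input and are not told to the processors.

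A lower bound for fluctuating noise also holds when only an upper bound on the noise is known [15], and against the noise-cancelling adversary of Feige and Kilian [6].

### Previous results

Gallager [7] showed that every function has complexity $O(n\log\log n)$. In a standard form of his protocol, groups of $\Theta(\log n)$ processors learn their members' bits by $O(\log\log n)$-fold repetition. Each group then jointly broadcasts a codeword of a good code. This uses only an upper bound on the noise, so it works in both models.

Goyal, Kindler and Saks [8] proved a matching lower bound for the $n$-bit identity function. For exact noise, they also gave $O(n)$ protocols for all symmetric functions, extending the result of Kushilevitz and Mansour [11] for thresholds. Without exact noise, OR has an $O(n)$ protocol [15], improving on [6].

Superlinear lower bounds are known for parity and majority in short-range geometric networks [1, 2], and for simulating general interactive protocols [3]. These do not apply to Boolean functions of one-bit inputs in the full broadcast model; see also [1, §1.1]. To my knowledge, the best lower bound for any such function at constant error, in any of the noise models above, was $\Omega(n)$.

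### New results

Let $x^a$ and $x^{ab}$ denote $x$ with the indicated bits flipped. Define an $n\times n$ matrix by $M_x(a,b)=f(x^{ab})$ for $a\ne b$ and $M_x(a,a)=0$. For uniform $x$, put
$$\mu(f)=\frac1n\,\mathbb E\|M_x\|_{\rm op}.$$
For $n\ge2$ we have $\frac1{2\sqrt n}\le\mu(f)<1$.

**Theorem 1.** With exact noise and uniform input, every protocol with $T$ broadcasts satisfies
$$\big|\mathbb E[f(x)\,\mathrm{out}]\big|\le\frac{\exp\big(C(1+T/n)\big)}{\log(1/\mu(f))},$$
where $C$ depends only on $\varepsilon$.

For an explicit example, let $v_a\in\mathbb F_2^{2r}$ be the binary expansion of $a \bmod 4^r$. Let $\mathrm{IP}(z)=\sum_{i\le r}z_iz_{r+i}$, and set
$$f_r(x)=(-1)^{\mathrm{IP}(\sum_a x_av_a)}.$$

**Corollary 2.** With exact noise:

1. The complexity of $f_r$ is $\Theta(n\log r)$, uniformly for $2\le r\le\lceil\log_4n\rceil$. For the largest $r$ it is $\Theta(n\log\log n)$.
2. All but an $o(1)$ fraction of Boolean functions have complexity $\Theta(n\log\log n)$.

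Thus every order of growth between $n$ and $n\log\log n$ occurs, and the lower bound $\Omega(n\log\log(1/\mu))$ is sharp at every scale.

**Theorem 3.** Fix $J$ and $\alpha\in(0,1]$. There is $c>0$ with the following property. Suppose that $\mathcal X\subseteq\{0,1\}^n$ is nonempty and every $x\in\mathcal X$ has at least $\alpha n$ Hamming neighbours in $\mathcal X$ with the opposite value of $f$. Then, with fluctuating noise, every protocol with $T\le cn\log\log n$ has success probability at most $\frac12+O((\log n)^{-1/20})$ on some input in $\mathcal X$.

The hypothesis holds for parity (take the whole cube) and for majority (take the two middle layers). It also holds for every function of average sensitivity $\Omega(n)$, since a graph of average degree $2d$ has a subgraph of minimum degree at least $d$. All these functions therefore have complexity $\Theta(n\log\log n)$. In particular, Gallager's protocol is optimal for parity, the problem it was designed for, among protocols that tolerate uncertainty in the noise.

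### Method

Both proofs study the likelihood of the transcript when two input bits are flipped.

For Theorem 1, we show that the mixed second differences of the log-likelihood are close to the negative of a Gram matrix. This is a finite-sample analogue of Le Cam's local asymptotic normality. The likelihood ratios then approximately have a small factorization norm, in the sense used in communication complexity [12], and cannot correlate with $M_x$.

For Theorem 3, we show that flipping an input bit can be imitated by a signed reweighting of the noise levels. A second moment argument shows that these reweightings average out.

The simulation in §2.1 adapts the reduction in [8]. Lemma 4 is a version of the pinning argument of [14, 16]. Analytic continuation is used in a related way in population recovery [13]. The input distribution in §5 follows the one used for noisy query complexity in [10].

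## 2. The structure of transcripts

Fix $\beta\in(0,1/4]$ and an integer $k\ge1$ with $T\le\beta kn$. We write
$$A\lesssim A'\quad\text{to mean}\quad A\le e^{Ck}A',$$
where $C$ depends only on $\beta$ and on $\varepsilon$ or $J$. Logarithms are natural unless a base is shown. The norm of a measure is its $\ell_1$ norm. We may assume that $n$ is large. Let $\mathcal T_a=\{t:s(t)=a\}$ and $k_a=|\mathcal T_a|$.

### 2.1 Transcripts are product sets

Given the coins and the bits received by $s(t)$, the broadcast at time $t$ equals $g_t(x_{s(t)})$ for some map $g_t:\{0,1\}\to\{0,1\}$. Call
$$\tau=(g_1,\dots,g_T,\mathrm{out})$$
the *transcript*. Its entropy is at most $\log(2\cdot4^T)\le kn$.

Generate the noise as follows. For every processor $j$ and time $t$, draw independent Bernoulli$(p_t)$ bits $N_{jt},N'_{jt}$. Call $N_{jt}$ the *pilot bit* and $x_{s(t)}\oplus N'_{jt}$ the *data bit*. A listener $j$ receives $g_t(0)$ XOR the pilot bit if $g_t$ is constant, and $g_t(0)$ XOR the data bit otherwise. This gives exactly the law of the original protocol.

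Let $Y_{ja}\in\{0,1\}^{2k_a}$ list the pilot and data bits of $j$ at the times in $\mathcal T_a$. Regard $Y$ as an array with rows $j$ and columns $a$. Given $\sigma=(x,p,\text{coins})$, its entries are independent. The law $Q_a$ of $Y_{ja}$ depends only on $x_a$ and $(p_t)_{t\in\mathcal T_a}$, which we call the *state* of column $a$. If $k_a\le k$, every atom of $Q_a$ has mass at least $e^{-Ck}$.

Fix the coins. For a sequence $\tau$, let $A_j(\tau)$ be the set of rows for which processor $j$, hearing what $\tau$ and that row prescribe, produces its own entries of $\tau$. Induction on time gives three facts.

* **(P1)** The transcript is $\tau$ if and only if row $j$ lies in $A_j(\tau)$ for every $j$. These sets do not depend on $x$ or $p$.
* **(P2)** Given all rows except row $j$, at most $2\cdot4^{k_j}$ sequences $\tau$ are consistent with them.
* **(P3)** Of the two bits for time $t$, membership in $A_j(\tau)$ can depend only on the pilot bit if $g_t$ is constant, and only on the data bit otherwise.

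### 2.2 Conditional laws

For $S\subseteq[n]$, let $Y_S$ denote the columns in $S$, and put $\omega=(\sigma,Y_S)$. By (P1), **the rows are independent given $(\omega,\tau)$**. Let $\nu_j$ be the conditional law of row $j$.

Let $E=\{a\}$ or $\{a,b\}$ be disjoint from $S$. Write $\nu_{jE}$ for the marginal of $\nu_j$ on $E$, and $Q_E=\bigotimes_{a\in E}Q_a$. For a fixed sequence $\tau$, put
$$G_{jE}(y)=\mathbb P(\text{row }j\in A_j(\tau)\mid\omega,\ Y_{jE}=y).$$
This function does not depend on the states of the columns in $E$. We have
$$\mathbb P(\tau\mid\omega)=\prod_j\sum_yQ_E(y)G_{jE}(y),\qquad \nu_{jE}\propto Q_EG_{jE}.\tag{1}$$

The *tilt* of a probability measure $\nu$ by a positive function $\rho$ is $\nu^\rho=\rho\nu/\nu(\rho)$. The triangle inequality gives
$$\|\nu^\rho-\tilde\nu^\rho\|\le2\,\frac{\max\rho}{\min\rho}\,\|\nu-\tilde\nu\|.\tag{2}$$
By (1), changing the states in $E$ tilts $\nu_{jE}$ and $Q_E$ by the same function.

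Define
$$V_E=\sum_j\|\nu_{jE}-Q_E\|^2,\qquad K_{ab}=\sum_j\|\nu_{jab}-\nu_{ja}\otimes\nu_{jb}\|^2.$$

**Lemma 4.** For any input distribution there is a set $S$ with $|S|\le\beta n$ such that the following holds. The set $\mathcal I=\{a\in[n]\setminus S:k_a\le k\}$ has at least $(1-2\beta)n$ elements. For an independent uniform pair $a\ne b$ in $\mathcal I$,
$$\mathbb EV_a\lesssim1,\qquad \mathbb EK_{ab}\lesssim\frac1n,\qquad \mathbb EV_{ab}\lesssim1.$$

*Proof.* Write $Y_a$ for column $a$. The columns are independent given $\sigma$, so for every $S$,
$$\sum_{a\in[n]\setminus S}I(Y_a;\tau\mid\sigma,Y_S)\le H(\tau)\le kn.\tag{3}$$
Independence also gives
$$I(Y_a;\tau\mid\sigma,Y_S,Y_b)-I(Y_a;\tau\mid\sigma,Y_S)=I(Y_a;Y_b\mid\tau,\sigma,Y_S).\tag{4}$$

Let $\iota(s)$ be the average of $I(Y_a;\tau\mid\sigma,Y_S)$ over $|S|=s$ and $a\notin S$. Put $m=\lceil\beta n\rceil$. Then $\iota(0)\ge0$, and $\iota(m)\le2k$ by (3). Hence $\iota(s+1)-\iota(s)\le2k/m$ for some $s<m$. For some $S$ of size $s$, the right side of (4) therefore has average at most $2k/m$ over pairs outside $S$.

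At most $T/k\le\beta n$ indices have $k_a>k$. Thus $|\mathcal I|\ge(1-2\beta)n\ge n/2$, and restricting these averages to $\mathcal I$ costs a constant factor.

By conditional independence of the rows,
$$I(Y_a;\tau\mid\omega)=\mathbb E\sum_j\mathrm{KL}(\nu_{ja}\|Q_a),\qquad I(Y_a;Y_b\mid\tau,\omega)=\mathbb E\sum_j\mathrm{KL}(\nu_{jab}\|\nu_{ja}\otimes\nu_{jb}).$$
Pinsker's inequality gives the first two bounds. The third follows from $V_{ab}\le3(V_a+V_b+K_{ab})$. ∎

## 3. Proof of Theorem 1

Take $\beta=1/4$ and $k=\max(1,\lceil4T/n\rceil)$. Apply Lemma 4 with uniform $x$, and let $a\neq b$ be its random pair.

Let $R_a$ be the factor by which $\mathbb P(\tau\mid\omega)$ changes when $x$ is replaced by $x^a$. Define $R_{ab}$ likewise. Let $\ell_a$ be the density of the flipped law of $Y_{ja}$ with respect to $Q_a$. It takes values in $[e^{-Ck},e^{Ck}]$. By (1),
$$R_a=\prod_j\nu_j(\ell_a),\qquad R_{ab}=\prod_j\nu_j(\ell_a\ell_b).$$
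Since $x^{ab}$ is uniform and the flips do not affect the law of $Y_S$,
$$\mathbb E[f(x)\,\mathrm{out}]=\mathbb E[M_x(a,b)\,R_{ab}\,\mathrm{out}].\tag{5}$$

Put $u_{ja}=\nu_j(\ell_a)-1$. Call $j$ *light* if $k_j\le\sqrt n$, and *heavy* otherwise. Let $u_a$ be the Euclidean vector $(u_{ja})_{j\text{ light}}$.

**Lemma 5.** We have $R_{ab}=R_aR_b\exp(-\langle u_a,u_b\rangle+\Delta)$ with $\mathbb E|\Delta|\lesssim n^{-1/4}$.

*Proof.* Set
$$w_j=\nu_j\big((\ell_a-1)(\ell_b-1)\big),\qquad c_j=w_j-u_{ja}u_{jb}.$$
Lemma 4 gives
$$\mathbb E\sum_ju_{ja}^2\lesssim1,\qquad \mathbb E\sum_jc_j^2\lesssim\frac1n.\tag{6}$$
Since $\nu_j(\ell_a\ell_b)=(1+u_{ja})(1+u_{jb})+c_j$,
$$\Delta=\sum_j\left[\log\Big(1+\frac{c_j}{(1+u_{ja})(1+u_{jb})}\Big)-c_j\right]+\sum_{j\text{ heavy}}c_j+\sum_{j\text{ light}}w_j.$$

*First sum.* The denominator and the argument of the logarithm both lie in $[e^{-Ck},e^{Ck}]$. The $j$th term therefore has absolute value $\lesssim c_j^2+|c_j|(|u_{ja}|+|u_{jb}|)$. By (6) and Cauchy–Schwarz, the sum has expected absolute value $\lesssim n^{-1/2}$.

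*Second sum.* At most $k\sqrt n$ processors are heavy. By (6) and Cauchy–Schwarz, the expected absolute value is $\lesssim n^{-1/4}$.

*Third sum.* Let $j\ne j'$. The rows are conditionally independent, so $w_jw_{j'}$ is the conditional expectation of
$$(\ell_a(Y_{ja})-1)(\ell_b(Y_{jb})-1)(\ell_a(Y_{j'a})-1)(\ell_b(Y_{j'b})-1).$$
Given only $(\omega,a,b)$, these four factors are independent with mean zero. Hence $\mathbb E[w_jw_{j'}]=0$, and
$$\mathbb E\Big(\sum_{j\text{ light}}w_j\Big)^2\le2\,\mathbb E\sum_jc_j^2+2\sum_{j\text{ light}}\mathbb E[u_{ja}^2u_{jb}^2].\tag{7}$$

Let $F_j(\tau)$ be the probability of $A_j(\tau)$ given $\omega$, and let $h_j=-\log F_j(\tau)$. This is the relative entropy of $\nu_j$ with respect to the law of row $j$ given $\omega$. That law is a product measure, so superadditivity and Pinsker's inequality give $\sum_{a\in\mathcal I}u_{ja}^2\lesssim h_j$. By (P2),
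$$\mathbb E[e^{h_j}\mid\omega]\le\sum_\tau\prod_{j'\ne j}F_{j'}(\tau)\le2\cdot4^{k_j}.$$
It follows that $\mathbb Eh_j^2=O((k_j+1)^2)$. Averaging over the pair,
$$\sum_{j\text{ light}}\mathbb E[u_{ja}^2u_{jb}^2]\lesssim\frac1{n^2}\sum_{j\text{ light}}(k_j+1)^2\le\frac{(\sqrt n+1)(T+n+1)}{n^2}\lesssim n^{-1/2}.$$
By (6) and (7), the third sum has expected absolute value $\lesssim n^{-1/4}$. ∎

Fix $B>0$. Given $(\omega,\tau)$, call an index $a$ *good* if $\|u_a\|_2^2\le B$ and $R_a\le e^{2B}$. Put
$$\widetilde R_{ab}=\mathbf 1\{a,b\text{ good}\}\,R_aR_b\,e^{-\langle u_a,u_b\rangle}.$$
Note that $\widetilde R_{ab}\le e^{5B}$.

**Lemma 6.** $\mathbb E|R_{ab}-\widetilde R_{ab}|\lesssim B^{-1}+e^{5B}n^{-1/4}$.

*Proof.* If $a,b$ are good and $R_{ab}\le e^{5B}$, the difference is at most $e^{5B}|\Delta|$. Otherwise it is at most $R_{ab}$. Let $\mathbb P'$ have density $R_{ab}$ with respect to $\mathbb P$. By Lemma 5 and symmetry, it suffices to show that each of the events
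$$\|u_a\|_2^2>B,\qquad R_{ab}>e^B,\qquad R_a>e^{2B}$$
has $\mathbb P'$-probability $\lesssim1/B$.

Under $\mathbb P'$, the transcript is generated from $x'=x^{ab}$, which is uniform and independent of $(a,b)$. Use primes for quantities computed with $x'$ in place of $x$. Lemma 4 gives $\mathbb E'V'_{ab}\lesssim1$. By (2),
$$\|u_a\|_2^2\lesssim V_{ab}\lesssim V'_{ab}.$$
Markov's inequality handles the first event.

Next, $1/R_{ab}=R'_{ab}=\prod_j(1+z_j)$, where $z_j=\nu'_j(\ell'_a\ell'_b)-1$. We have $\mathbb E'z_j=0$, $1+z_j\ge e^{-Ck}$ and $\sum_jz_j^2\lesssim V'_{ab}$. The inequality $-\log(1+z)\le-z+z^2/(1+z)$ gives $\mathbb E'\log R_{ab}\lesssim1$. The negative part of $\log R_{ab}$ has expectation at most $\mathbb E'[1/R_{ab}]=1$. So its positive part has expectation $\lesssim1$, which handles the second event.

Finally, $\mathbb E'[R_a/R_{ab}]=1$, so $\mathbb P'(R_a>e^{2B})\le e^{-B}+\mathbb P'(R_{ab}>e^B)$. ∎

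To finish the proof, let $\Phi(u)=\bigoplus_{d\ge0}u^{\otimes d}/\sqrt{d!}$, so that $\langle\Phi(u),\Phi(v)\rangle=e^{\langle u,v\rangle}$. For fixed $(\omega,\tau)$,
$$\widetilde R_{ab}=\big\langle\mathbf 1\{a\text{ good}\}R_a\Phi(u_a),\ \mathbf 1\{b\text{ good}\}R_b\Phi(-u_b)\big\rangle.$$
Both vectors have norm at most $e^{5B/2}$. Consequently,
$$\Big|\sum_{a,b\in\mathcal I}M_x(a,b)\widetilde R_{ab}\Big|\le e^{5B}\,|\mathcal I|\,\|M_x\|_{\rm op}.$$
Divide by $|\mathcal I|(|\mathcal I|-1)$ and use (5) and Lemma 6. With $\mu=\mu(f)$, this gives
$$|\mathbb E[f(x)\,\mathrm{out}]|\lesssim B^{-1}+e^{5B}(\mu+n^{-1/4}).$$
Now $n^{-1/4}\le\sqrt{2\mu}$. Taking $B=\frac1{20}\log(1/\mu)$ makes the right side $O(1/\log(1/\mu))$. This proves Theorem 1. ∎

## 4. Proof of Corollary 2

**Random functions.** For fixed $x$ and random $f$, the entries of $M_x$ above the diagonal are independent signs. Thus $\mathbb E\|M_x\|_{\rm op}^4\le\mathbb E\operatorname{tr}M_x^4\le2n^3$. By Markov's inequality, $\mu(f)\le n^{-1/8}$ with probability $1-o(1)$. Apply Theorem 1 and Gallager's upper bound.

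**Lower bound for $f_r$.** The polar bilinear form of IP is nondegenerate. So for each $z$, the matrix $((-1)^{\mathrm{IP}(z+v+v')})_{v,v'}$ is a Hadamard matrix, of norm $2^r$. Take $z=\sum_ax_av_a$. Then $M_x+f(x)\,\mathrm{Id}$ is a submatrix of the tensor product of this matrix with the all-ones matrix of order $\lceil n/4^r\rceil$. Hence
$$\mu(f_r)\le\frac{2^r\lceil n/4^r\rceil+1}{n}\le10\cdot2^{-r}.$$
Theorem 1 gives $T=\Omega(n\log r)$ once $r$ exceeds a constant. For bounded $r$, the function depends on $\Omega(n)$ inputs, and each of their owners must speak.

**Upper bound for $f_r$.** We use a variant of the weight protocol of [8]. It suffices to find the Hamming weights of $x$ on $2r$ fixed sets. Let $\Lambda$ be a large constant and put $\theta=\Lambda r/\sqrt n=o(1)$.

First, every processor repeats its bit $O(\log r)$ times. Majority decoding gives each processor an independent noisy copy of $x$ with a known crossover probability $\gamma\le(\Lambda r)^{-3}$. Each processor adds this noise to its own bit itself.

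Fix one of the sets $A$. Let $w$ be the weight of $x$ on $A$, and $N$ the weight of a noisy copy on $A$. Then $\mathbb EN=\gamma|A|+(1-2\gamma)w$ and $\operatorname{Var}N\le\gamma n$. By Chebyshev's inequality, the copy held by processor $0$ locates $w$ to within $1/\theta$, except with probability $O(1/(\Lambda r))$.

With $\lambda=1-\gamma+\gamma e^{i\theta}$, we have
$$\mathbb Ee^{i\theta N}=\lambda^{|A|}e^{i\theta'w},\qquad\theta'=\theta-2\arg\lambda\in[\theta/2,\theta],\qquad|\lambda|^{|A|}\ge(1-\gamma\theta^2)^{n/2}\ge\tfrac12.$$
Assign $\lfloor n/(2r)\rfloor$ processors to $A$. Each broadcasts two random signs with means $\cos\theta N$ and $\sin\theta N$, using its own copy. The channel multiplies these means by $1-2\varepsilon$. By Chebyshev's inequality again, processor $0$ estimates $e^{i\theta'w}$ to within $\theta/10$, except with probability $O(1/(\Lambda^2r))$.

Distinct integers in a window of length $2/\theta$ give values of $e^{i\theta'w}$ more than $\theta/5$ apart. So the two estimates determine $w$. A union bound over the $2r$ sets completes the proof. ∎

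## 5. Proof of Theorem 3

Set
$$\beta=\alpha/4,\qquad k=\lfloor c_0\log\log n\rfloor,\qquad B=(\log n)^{1/10}.$$
Choose $c_0>0$ so small that each of the finitely many factors $e^{Ck}$ below is at most $(\log n)^{1/10}$. With $c=\beta c_0/2$, the hypothesis gives $T\le\beta kn$. Choose $S$ and $\mathcal I$ by Lemma 4, with $x$ uniform on $\mathcal X$.

### 5.1 Replacing the noise level p by 1 − p

Define the complex domain
$$\Omega=\Big\{\frac1{1+e^{-s}}:\ |\operatorname{Im}s|<\frac{\pi}{16k}\Big\}.$$
It contains $(0,1)$. For $z\in\Omega$, both $z$ and $1-z$ have argument less than $\pi/(16k)$ in absolute value.

**Lemma 7.** There is a real function $\varphi$ on $J$ with $\max(1,\sup|\varphi|)^k=n^{o(1)}$ such that, for $p$ uniform on $J$ and every polynomial $\Psi$,
$$\big|\mathbb E[\varphi(p)\Psi(p)]-\mathbb E\Psi(1-p)\big|\le\eta\sup_\Omega|\Psi|,\qquad\eta=\exp\big(-\tfrac17(\log n)^{2/5}\big).$$

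*Proof.* Let $s_0$ be the value of $s=\log\frac z{1-z}$ at the midpoint of $J$. The map $\zeta(z)=\tanh(4k(s-s_0))$ takes $\Omega$ conformally onto the unit disc. For large $n$, $\zeta(J)$ contains $[-\frac12,\frac12]$. For $p\in J$, the point $\xi=\zeta(1-p)$ is real, lies outside $\zeta(J)$, and satisfies
$$1-\xi^2\ge e^{-Ck}\ge\kappa:=(\log n)^{-1/10}.$$
Put $h=\Psi\circ\zeta^{-1}$, and normalize so that $|h|\le1$.

Let $m=\lceil\sqrt{\log n}\rceil$. For $u\in[0,1]$, take the nodes $\zeta_l=-\frac12+\frac{l-u}m$, $1\le l\le m$. Let
$$\Pi(w)=\prod_lb_l(w),\qquad b_l(w)=\frac{w-\zeta_l}{1-\zeta_lw}.$$
Apply the residue theorem to $\Pi(\xi)h(w)/(\Pi(w)(w-\xi))$ on circles whose radii tend to $1$. Since $|\Pi|=1$ on the unit circle,
$$\Big|h(\xi)-\sum_lq_lh(\zeta_l)\Big|\le\frac{|\Pi(\xi)|}{1-|\xi|},\qquad q_l=\frac{1-\zeta_l^2}{1-\zeta_l\xi}\prod_{l'\ne l}\frac{b_{l'}(\xi)}{b_{l'}(\zeta_l)}.$$
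We have
$$1-b_l(\xi)^2=\frac{(1-\xi^2)(1-\zeta_l^2)}{(1-\zeta_l\xi)^2}\ge\frac\kappa3.$$
The error is therefore at most $(2/\kappa)e^{-\kappa m/6}\le\eta$. Also $|b_{l'}(\zeta_l)|\ge1/(2m)$ for $l'\ne l$, so the real numbers $q_l$ satisfy $|q_l|\le(2m)^m$.

Average over uniform $u$ and $p$. The sum $\sum_lq_lh(\zeta_l)$ becomes the integral of $h$ over $[-\frac12,\frac12]$ against a real density. This density does not depend on $h$ and is bounded by $m(2m)^m$. Changing variables back to $J$, where $|\zeta'|=O(k)$, gives $\varphi$ with $\sup|\varphi|=O(km(2m)^m)$. The $k$th power of this bound is $n^{o(1)}$. ∎

### 5.2 An input flip is a reweighting of the noise levels

For $a\in\mathcal I$, define
$$W_a=\prod_{t\in\mathcal T_a:\ g_t\text{ nonconstant}}\varphi(p_t).$$
Then $|W_a|\le n^{o(1)}$ uniformly.

For $E=\{a\}$ or $\{a,b\}$ in $\mathcal I$, let $\nu^\circ_{jE}$ be the probability measure proportional to $G_{jE}$. Put
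$$U_E=\Big(\sum_j\|\nu^\circ_{jE}-\mathrm{unif}\|^2\Big)^{1/2}.$$
Neither $\nu^\circ_{jE}$ nor $U_E$ depends on the states of the columns in $E$. Let $\mathcal T_E=\bigcup_{a\in E}\mathcal T_a$.

**Lemma 8.** Fix $E$, and fix all of $\omega$ except $(p_t)_{t\in\mathcal T_E}$. Let $\psi(\tau)\in[-1,1]$ vanish whenever $U_E>2B+3$. Then
$$\Big|\mathbb E\Big[\psi\prod_{a\in E}W_a\Big]-\mathbb E^E[\psi]\Big|\le\frac1{\log n},$$
where under $\mathbb E^E$ the transcript is generated with the inputs in $E$ flipped.

*Proof.* The unfixed $p_t$ are still independent and uniform, because $E$ is disjoint from $S$. By (1), the probability of $\tau$ is a polynomial in them:
$$P_z(\tau)=\prod_jF_j(z),\qquad F_j(z)=\sum_yQ_z(y)G_{jE}(y).$$
Here $Q_z$ is $Q_E$ with $z_t$ in place of $p_t$. We discard transcripts for which some $G_{jE}$ is identically zero, since then $P_z(\tau)=0$ for all $z$.

*Step 1: a bound for complex noise levels.* Let $z\in\Omega^{\mathcal T_E}$. Each $Q_z(y)$ is a product of at most $4k$ factors of the form $z_t$ or $1-z_t$. Hence $|\operatorname{Im}Q_z(y)|\le\operatorname{Re}Q_z(y)$. Also $\sum_yQ_z(y)=1$, so $\operatorname{Re}Q_z$ is a probability vector and $\operatorname{Im}Q_z$ sums to zero.

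Using $\operatorname{Re}Q_z$ as the law of $Y_{jE}$ in every row, (P1) gives
$$\sum_\tau\prod_j\operatorname{Re}F_j(z)=1.\tag{8}$$
Let $\bar G_j$ be the uniform average of $G_{jE}$, and put
$$\delta_j=\max_y|G_{jE}(y)/\bar G_j-1|\le16^k\|\nu^\circ_{jE}-\mathrm{unif}\|.$$
Then
$$|\operatorname{Im}F_j|\le\delta_j\bar G_j,\qquad\operatorname{Re}F_j\ge(1-\delta_j)\bar G_j,\qquad|\operatorname{Im}F_j|\le\operatorname{Re}F_j.$$
Use the first two inequalities if $\delta_j\le\frac12$, and the third otherwise. In both cases $|\operatorname{Im}F_j|\le2\delta_j\operatorname{Re}F_j$, so $|F_j|\le e^{2\delta_j^2}\operatorname{Re}F_j$. With (8), this yields
$$\sum_\tau|\psi(\tau)||P_z(\tau)|\le H:=\exp\big(2\cdot256^k(2B+3)^2\big)=\exp\big(O((\log n)^{3/10})\big).\tag{9}$$

*Step 2: extrapolation.* For $D\subseteq\mathcal T_E$, let $\Psi_D(z)$ be the sum of $\psi(\tau)P_z(\tau)$ over those $\tau$ whose nonconstant maps at times in $\mathcal T_E$ occur exactly at $D$. By (9), $|\Psi_D|\le H$ on $\Omega^{\mathcal T_E}$.

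For these transcripts, (P3) shows that flipping the inputs in $E$ has the same effect as replacing $p_t$ by $1-p_t$ for all $t\in D$. Their weight $\prod_{a\in E}W_a$ equals $\prod_{t\in D}\varphi(p_t)$.

In the supremum norm on $\Omega$, the functional $\Psi\mapsto\mathbb E\Psi(1-p)$ has norm at most $1$. By Lemma 7, it differs from $\Psi\mapsto\mathbb E[\varphi(p)\Psi(p)]$ by at most $\eta$. Apply these functionals one variable at a time. The contributions of $D$ to the two expectations then differ by at most $((1+\eta)^{2k}-1)H$.

There are at most $4^k$ sets $D$, and $4^k((1+\eta)^{2k}-1)H\le1/\log n$ for large $n$. ∎

### 5.3 The reweightings average out

For $x\in\mathcal X$, let
$$\mathcal D(x)=\{a\in\mathcal I:x^a\in\mathcal X,\ f(x^a)=-f(x)\}.$$
Then $\alpha n/2\le|\mathcal D(x)|\le n$. From now on, draw $x$ with probability proportional to $|\mathcal D(x)|$, and draw $a,b$ independently and uniformly from $\mathcal D(x)$. Since $(x,a)$ is a uniform directed edge of a graph,
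$$(x^a,a)\text{ has the same law as }(x,a).\tag{10}$$
Also $\mathbb P(a=b)=O(1/n)$. The law of $(x,a)$, and the law of $(x,a,b)$ restricted to $a\ne b$, have bounded densities with respect to the laws used in Lemma 4.

For $a\ne b$, put
$$\Gamma=\Big(\sum_j\|\nu^\circ_{jab}-\nu^\circ_{ja}\otimes\nu^\circ_{jb}\|^2\Big)^{1/2}.$$
The measure $\nu^\circ_{jE}$ is the tilt of $\nu_{jE}$ by $1/Q_E$. So (2) and Lemma 4 give
$$\mathbb EU_a^2\lesssim1,\qquad\mathbb E[\Gamma;\,a\ne b]\lesssim n^{-1/2}.\tag{11}$$

Let $\chi$ equal $1$ on $[0,B]$, equal $0$ on $[B+1,\infty)$, and be linear in between. Put $\chi_a=\chi(U_a)$ and
$$Z=\frac1{|\mathcal D(x)|}\sum_{a\in\mathcal D(x)}\chi_aW_a.$$
By (11), $\delta:=1-\mathbb E\chi_a=O((\log n)^{-1/10})$.

**First moments.** The cutoff $\chi_a$ does not depend on the state of column $a$. Apply Lemma 8 with $E=\{a\}$, first to $\psi=\chi_a$ and then to $\psi=\chi_af(x)\,\mathrm{out}$. Using (10) and $f(x^a)=-f(x)$, we obtain
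$$\mathbb EZ=1-\delta+O(1/\log n),\tag{12}$$
$$\mathbb E[Zf(x)\,\mathrm{out}]=-\mathbb E[\chi_af(x)\,\mathrm{out}]+O(1/\log n).\tag{13}$$

**Second moment.** We have $\mathbb EZ^2=\mathbb E[\chi_a\chi_bW_aW_b]$. To apply Lemma 8 when $a\ne b$, we need a cutoff that depends on neither column's state.

Define $\hat U_a$ and $\hat U_b$ like $U_a$ and $U_b$, but using the two marginals of $\nu^\circ_{jab}$. Put
$$\chi_{ab}=\chi(\hat U_a)\chi(\hat U_b)\mathbf 1\{U_{ab}\le2B+3\}.$$
This depends only on the measures $\nu^\circ_{jab}$, as required. The triangle inequality gives
$$|\hat U_a-U_a|\le\Gamma,\qquad|\hat U_b-U_b|\le\Gamma,\qquad U_{ab}\le U_a+U_b+\Gamma.$$
In particular, if $\chi_a\chi_b>0$ and $U_{ab}>2B+3$, then $\Gamma>1$. Since $\chi$ is 1-Lipschitz, it follows that $|\chi_{ab}-\chi_a\chi_b|\le3\Gamma$.

By (11) and $|W_a|\le n^{o(1)}$,
$$\mathbb EZ^2\le\mathbb E[\chi_{ab}W_aW_b;\,a\ne b]+n^{-1/2+o(1)}.$$
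Apply Lemma 8 with $E=\{a,b\}$ and $\psi=\chi_{ab}$. Since $\mathbb E^E[\chi_{ab}]\le1$, we get
$$\mathbb EZ^2\le1+O(1/\log n).\tag{14}$$

**Conclusion.** By (12) and (14), $\mathbb E(Z-1)^2=O((\log n)^{-1/10})$. Then (13) gives
$$2\,|\mathbb E[f(x)\,\mathrm{out}]|\le\mathbb E|Z-1|+\delta+O(1/\log n)=O((\log n)^{-1/20}).$$
The average success probability under our distribution on $\mathcal X$ is therefore $\frac12+O((\log n)^{-1/20})$. This proves Theorem 3. ∎

## 6. Remarks

**Computation time.** If all processors broadcast once per synchronous step, our lower bounds and Gallager's protocol give computation time $\Theta(\log\log n)$ for the hardest functions above. This cost is invisible to the bounds of [17], since the output is one bit and the diameter is one.

**Scope.** The fixed schedule and the bit-flip noise are the standard assumptions of [7, 8], and both matter. In a model with adaptive speakers and collisions, $O(n)$ rounds suffice [4]. With erasures in place of flips, $O(n\log^*n)$ broadcasts suffice [9]. Theorem 3 uses noise levels that vary between broadcasts. It does not address unknown noise levels that stay constant in time.
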